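\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Sample}{\mathsf{Sample}}
\newcommand{\Halve}{\mathsf{HalveLoad}}

\title{Private Distances from Hopset Hierarchies:\\ Breaking the $\sqrt n$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In private distance release, an $n$-vertex graph is public, its edge weights are private, and its distances must be published under differential privacy (DP). The best known additive error for all pairs is $\tO(\sqrt n)$ under $(\eps,\delta)$-DP and $\tO(n^{2/3})$ under $\eps$-DP [Chen et al., SODA 2023; Fan, Li and Li, NeurIPS 2022]. It has been open whether these bounds can be improved in general graphs.

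We improve both, by adapting the hopset hierarchies of Kogan and Parter [FOCS 2022] to a setting in which the shortest paths cannot be revealed. We give polynomial-time algorithms with the following guarantees, for arbitrary nonnegative weights and constant $\eps$.
\begin{itemize}
\item \textbf{Single-source} distances in any directed or undirected graph can be released with \textbf{polylogarithmic} error under $\eps$-DP.
\item \textbf{All-pairs} distances can be released with error $\tO(n^{1/3})$ under $(\eps,\delta)$-DP and $\tO(\sqrt n)$ under $\eps$-DP. For planar and minor-free graphs the first bound drops to $\tO(n^{1/4})$.
\item In undirected graphs, \textbf{stretch} $2k-1$ allows additive error $\tO(n^{1/(2k)})$ under $(\eps,\delta)$-DP. The earlier bound stayed above $n^{1/3}$ for every stretch.
\end{itemize}
The known lower bound for all pairs is $\widetilde\Omega(n^{1/4})$, so the optimal exponent for general graphs now lies between $1/4$ and $1/3$.
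\end{abstract}

\section{Introduction}

\subsection{Private Distances vs.\ Hopsets}

This paper studies how accurately the distances of a graph can be published when its edge weights are sensitive. The standard example is a road network. The map is known to everyone, but the travel times reflect the movements of individuals. The following model is due to Sealfon \cite{Sea16}.

\begin{defn}[Private Distance Release]
A graph $G=(V,E)$ is public. Weight vectors $w,w'\in\mathbb R_{\ge0}^E$ are \emph{neighbors} if $\|w-w'\|_1\le1$. An algorithm $\mathcal A$ is $(\eps,\delta)$-DP if
\[
\Pr[\mathcal A(w)\in Y]\le e^\eps\Pr[\mathcal A(w')\in Y]+\delta
\]
for all neighbors $w,w'$ and all events $Y$. It is $\eps$-DP if this holds with $\delta=0$. Its \emph{error} is the largest absolute difference between a released estimate and the corresponding true distance.
\end{defn}

\noindent\textbf{Upper bounds.} Adding noise to each edge gives error $\tO(n)$, and on trees polylogarithmic error is possible \cite{Sea16}. Sealfon asked whether general graphs admit sublinear error. Chen, Ghazi, Kumar, Manurangsi, Narayanan, Nelson and Xu \cite{CGK23} obtained $\tO(\sqrt n)$ under $(\eps,\delta)$-DP and $\tO(n^{2/3})$ under $\eps$-DP. The first bound was found independently by Fan, Li and Li \cite{FLL22}. To our knowledge these are still the best bounds for general graphs.

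Better bounds are known under restrictions. For weights bounded by a constant, \cite{CGK23} achieves error $n^{\sqrt2-1+o(1)}$. For minor-free graphs with weights at most $W$, Dinitz, Fan, Liu, Upadhyay and Zou \cite{DFL25} achieve $\tO((nW)^{1/3})$.

\smallskip
\noindent\textbf{Lower bounds.} An $\Omega(n^{1/6})$ lower bound was proved in \cite{CGK23} using the discrepancy of shortest paths. Bodwin, Deng, Gao, Hoppenworth, Upadhyay and Wang \cite{BDG24} raised it to $\widetilde\Omega(n^{1/4})$. Both hold for sufficiently small constants $\eps,\delta$.

\smallskip
\noindent\textbf{The $\sqrt n$ barrier.} The upper bound is a noisy version of the sampling hopset of Ullman and Yannakakis \cite{UY91}. One samples $\tO(n/h)$ hubs and publishes all distances between hubs, with noise $\tO(n/h)$. Noisy edges cover the first and last $h$ hops of each path. The two errors balance at $h=\sqrt n$.

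If the shortest paths are public and only the quantities summed along them are private, one can apply the tree algorithm to each hub and do better \cite{DGUW23}. In our model the paths depend on the private weights. Moreover, publishing even one nearly shortest path can require error $\Omega(n)$ \cite{Sea16}. This leaves the question:
\begin{quote}
\emph{Can all distances of a general weighted graph be released privately with error polynomially smaller than $\sqrt n$?}
\end{quote}

\subsection{New Results}

We answer the question affirmatively. Throughout, $\eps\in(0,1]$, $\delta\in(0,1/2]$, and $\tO(\cdot)$ hides powers of $\log n$. All algorithms run in expected time polynomial in the input size and $1/\eps$, under the customary convention of exact real arithmetic and sampling.

\smallskip
\noindent\textbf{Single-Source Distances.} Our main theorem says that, for one source, general graphs are as easy as trees up to logarithmic factors.

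\begin{thm}[\textbf{Private Single-Source Distances}]\label{thm:sssp}
There is an $\eps$-DP algorithm that, given a directed or undirected graph and a public nonempty set $A\subseteq V$, outputs estimates $U(v)$ such that, with probability at least $1-n^{-4}$,
\[
\dist_w(A,v)\le U(v)\le \dist_w(A,v)+O(\eps^{-1}\log^{23}n)\qquad\text{for all }v\in V.
\]
\end{thm}
We have not optimized the power of the logarithm. The hub argument above gives only $\tO(\sqrt n)$ for this task under $\eps$-DP, and $\tO(n^{1/3})$ under $(\eps,\delta)$-DP.

\smallskip
\noindent\textbf{All-Pairs Distances.} The next three theorems hold with probability $1-O(1/n)$.

\begin{thm}[\textbf{Private All-Pairs Distances}]\label{thm:apsp}
All distances of a directed or undirected graph can be released with error $\tO((n\log(1/\delta))^{1/3}/\eps)$ under $(\eps,\delta)$-DP, and with error $\tO(\sqrt n/\eps)$ under $\eps$-DP.
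\end{thm}

Call $G$ \emph{$s$-separable} if, in every subgraph of its underlying undirected graph, one can find in polynomial time at most $s$ vertices whose removal leaves components with at most $2/3$ of the subgraph's vertices each. Planar graphs, and graphs excluding a fixed minor, are $O(\sqrt n)$-separable \cite{LT79,AST90}.

\begin{thm}[\textbf{Separable Graphs}]\label{thm:sep}
All distances of an $s$-separable graph can be released with error $\tO(\sqrt{s\log(1/\delta)}/\eps)$ under $(\eps,\delta)$-DP, and with error $\tO(s/\eps)$ under $\eps$-DP.
\end{thm}
For minor-free graphs this gives $\tO(n^{1/4})$. It improves the exponent of \cite{DFL25} and removes the dependence on $W$.

\smallskip
\noindent\textbf{Distances with Stretch.} In \cite{CGK23}, allowing stretch $k$ lowers the additive error to $\tO(n^{1/3+O(1/k)})$ under $(\eps,\delta)$-DP and to $\tO(n^{1/2+O(1/k)})$ under $\eps$-DP. We show that the exponent can be made to tend to zero.

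\begin{thm}[\textbf{Stretch vs.\ Additive Error}]\label{thm:stretch}
For every undirected graph and integer $2\le k\le\log_2 n$, one can release estimates $D(u,v)$ with
\[
\dist_w(u,v)\le D(u,v)\le(2k-1)\dist_w(u,v)+\alpha\qquad\text{for all }u,v.
\]
Here $\alpha=\tO(n^{1/(2k)}\sqrt{\log(1/\delta)}/\eps)$ under $(\eps,\delta)$-DP, and $\alpha=\tO(n^{1/k}/\eps)$ under $\eps$-DP. In particular, stretch $O(\log n)$ allows polylogarithmic additive error.
\end{thm}

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|c|}
\hline
 & \multicolumn{2}{c|}{$\eps$-DP} & \multicolumn{2}{c|}{$(\eps,\delta)$-DP}\\
 & Previous & \textbf{New} & Previous & \textbf{New}\\ \hline
Single source & $n^{1/2}$ & polylog & $n^{1/3}$ & polylog\\
All pairs & $n^{2/3}$ & $n^{1/2}$ & $n^{1/2}$ & $n^{1/3}$\\
All pairs, stretch $2k-1$ & $n^{1/2+O(1/k)}$ & $n^{1/k}$ & $n^{1/3+O(1/k)}$ & $n^{1/(2k)}$\\ \hline
\end{tabular}
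\caption{Additive error in general graphs, up to factors polynomial in $\log n$, $\log(1/\delta)$ and $1/\eps$. The last row is for undirected graphs. Previous bounds are from \cite{CGK23,FLL22} or, in the first row, from their hub argument.}
\end{table}

\subsection{Technical Overview}

\noindent\textbf{Hopset Hierarchies.} Kogan and Parter \cite{KP22} construct distance preservers from a sequence of hopsets $H_i$ with decreasing hopbounds $\beta_i$. Once level $i-1$ is in place, every pair has a nearly shortest path with at most $\beta_{i-1}$ \emph{missing} edges. Level $i$ therefore costs only $|H_i|\cdot\beta_{i-1}$. The first factor grows as the second shrinks, so no level is expensive. We use this idea with a different measure of what is missing.

\smallskip
\noindent\textbf{New Notion: Missing Load.} A published upper bound $U(v)$ is a shortcut edge from the source to $v$. Each vertex is then reached by one shortcut followed by some edges of $G$. These edges are missing, in the sense that their weights are not public. What matters for privacy is their \emph{load}, the number of vertices for which a given edge is missing.

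Suppose $N$ vertices are served with load at most $c$. The total length of their paths then has sensitivity $c$, and $2N/c$ well-chosen shortcuts halve the load. The exponential mechanism \cite{MT07} loses roughly the number of objects selected times the sensitivity. A level therefore costs
\[
(\text{number of new shortcuts})\times(\text{previous load})=O(N),
\]
up to logarithmic factors, regardless of $c$. After $O(\log n)$ levels the load is zero and nothing is missing. On a path, this hierarchy resembles the binary tree mechanism \cite{DNPR10,CSS11}.

\smallskip
\noindent\textbf{Hiding the Paths.} We never output a path. A choice of shortcuts is scored by the value of a flow problem in which the loads are capacity constraints. Its sensitivity is then bounded on every input, whatever the true shortest paths are. Capacitated flows were used in a similar way for node privacy in \cite{KNRS13,RS16}.

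Choosing the endpoints of the shortcuts is a facility location problem. To keep the running time polynomial we privately sample a fractional solution. We keep the facilities that are substantially open, discard half of the others at random, and repeat.

\smallskip
\noindent\textbf{From Average to Maximum Error.} One pass through the hierarchy gives small error on average. We make the loss proportional to the number of vertices that are still inaccurate, without learning which ones they are. Each pass then halves their number, and $O(\log n)$ passes halve the maximum error.

\smallskip
\noindent\textbf{A Concluding Remark.} We do not close the gap between $n^{1/4}$ and $n^{1/3}$ for general graphs. Our algorithm pays $\tO(h)$ for a shortest path with $h$ hops. Error $\tO(\sqrt h)$ for such paths, together with Theorem~\ref{thm:sssp}, would match the lower bound.

\subsection{Preliminaries}

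Graphs are simple, and $n$ is an upper bound on $|V|$, which we may assume is large. Paths are simple and may consist of one vertex. We write $y_+=\max\{y,0\}$ and $\ell=10\ln n$. An event holds \emph{w.h.p.} if it fails with probability $O(n^{-5})$. Reachability is public, so infinite distances are reported exactly.

\begin{fact}[Composition \cite{DMNS06,DRV10}]\label{fact:comp}
An adaptive sequence of $\eps_i$-DP algorithms is $(\sum_i\eps_i)$-DP. A sequence of $m$ algorithms, each $\eps/\sqrt{8m\ln(1/\delta)}$-DP, is $(\eps,\delta)$-DP.
\end{fact}

\begin{lem}[Noisy Edges \cite{Sea16}]\label{lem:edges}
Let $\tau=16\ln n/\eps$. There is an $(\eps/2)$-DP algorithm that outputs $\hat w\ge0$ such that, w.h.p., $w_e\le\hat w_e\le w_e+2\tau$ for all $e$.
\end{lem}
\begin{proof}
Set $\hat w_e=(w_e+\tau+\mathrm{Lap}(2/\eps))_+$. This is the Laplace mechanism, and each noise term exceeds $\tau$ in absolute value with probability $n^{-8}$.
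\end{proof}

Apart from this, we access the weights only through the following instance of the exponential mechanism. Let $S\subseteq V$, $\lambda>0$ and $\theta\in(0,1]$. Let $F=F_w:[0,2]^S\to\mathbb R$ be continuous and nondecreasing in each coordinate. The procedure $\Sample(F,\lambda,\theta)$ outputs $x\in[0,2]^S$ with density proportional to
\[
\exp\big(\beta(F(x)-\lambda\|x\|_1)\big),\qquad\text{where }\beta=\ell/(\lambda\theta).
\]
We say $F$ has \emph{sensitivity} $B$ if $|F_w(x)-F_{w'}(x)|\le B$ for all $x$ and all neighbors $w,w'$.

\begin{lem}\label{lem:sample}
If $F$ has sensitivity $B$, then $\Sample(F,\lambda,\theta)$ is $2\ell B/(\lambda\theta)$-DP. Each of the following holds w.h.p.
\begin{enumerate}
\item[(a)] For a fixed $y\in[0,1]^S$, we have $F(x)\ge F(y)-\lambda\|y\|_1-\lambda\theta$.
\item[(b)] If $0\le F\le K$, then at most $3K/(\lambda\theta)$ coordinates of $x$ exceed $\theta$.
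\item[(c)] Suppose $r\in[0,1]^S$ and, for each $v$, the function $F$ does not depend on $x_v$ in the region $x_v\ge r_v$. Then $x_v\le r_v+\theta$ for all $v$.
\end{enumerate}
\end{lem}
\begin{proof}
Passing to a neighbor changes the unnormalized density, and hence its integral, by a factor of at most $e^{\beta B}$. This proves privacy.

Let $\pi$ be the product of exponential distributions of rate $m=\beta\lambda=\ell/\theta$, each conditioned on $[0,2]$. The output has density $e^{\beta F}/Z$ with respect to $\pi$, where $Z=\mathbb E_\pi e^{\beta F}$.

(a) We have $\Pr_\pi[x\ge y]\ge\prod_v e^{-my_v}(1-e^{-m})\ge\frac12e^{-m\|y\|_1}$. By monotonicity, $Z\ge\frac12e^{\beta(F(y)-\lambda\|y\|_1)}$. The failure probability is therefore at most $2e^{-\beta\lambda\theta}=2n^{-10}$.

(b) Let $k$ be the least integer larger than $3K/(\lambda\theta)$. Under $\pi$, at least $k$ coordinates exceed $\theta$ with probability at most $(ne^{-\ell})^k=e^{-0.9\ell k}$. The density with respect to $\pi$ is at most $e^{\beta K}\le e^{\ell k/3}$. The product of these two bounds is at most $e^{-\ell/2}=n^{-5}$.

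(c) Condition on the other coordinates and on $x_v\ge r_v$. Then $x_v-r_v$ is a truncated exponential variable of rate $m$. It exceeds $\theta$ with probability at most $n^{-10}$. Take a union bound over $v$.
\end{proof}

\begin{fact}[Log-Concave Sampling \cite{BST14,MV22}]\label{fact:lc}
Let $f:[0,2]^k\to\mathbb R$ be concave and $\Gamma$-Lipschitz, and let $\kappa\in(0,1)$. With an expected $\mathrm{poly}(k,\Gamma,1/\kappa)$ arithmetic operations and evaluations of $f$, one can draw from a distribution whose density is everywhere within a factor $e^{\pm\kappa}$ of $e^f/\int e^f$.
\end{fact}

\section{The Key Reduction: Load $2c'+1$ $\to$ Load $c'$}\label{sec:key}

Let $G$ be directed, let every vertex be reachable from $A$, and write $d(v)=\dist_w(A,v)$. We fix the parameters
\[
L=\lceil\log_2n\rceil+1,\qquad J=6L,\qquad \eta=\frac1{120L^3},\qquad\theta=\frac{\eta^2}{2\ell}.
\]
In this section we are given a public number $\Lambda>0$, public \emph{estimates} $U:V\to\mathbb R$, and public \emph{prizes} $p:V\to\mathbb R$. One should think of $p(t)$ as the bound on $d(t)$ that we are trying to beat. These inputs are \emph{admissible} if
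\[
d\le U\le d+\Lambda\qquad\text{and}\qquad p\le d+\Lambda.
\]
Let $X=\{t:p(t)>d(t)\}$ and $N=|X|$. The algorithm uses neither $X$ nor $N$.

\begin{defn}[$c$-Missing Routing]
A \emph{$c$-missing routing} assigns nonnegative masses to paths of $G$ so that the paths ending at any vertex have total mass at most $1$, and the paths containing any edge have total mass at most $c$. The \emph{gain} of a $u$-$t$ path $P$ is $p(t)-U(u)-w(P)$. We write $\val_c(U)$ for the maximum mass-weighted total gain of a $c$-missing routing.
\end{defn}

The key lemma halves the load while losing little per vertex of $X$.

\begin{lem}[\textbf{One Level of the Hierarchy}]\label{lem:key}
Let $c=2c'+1$ for an integer $c'\ge0$. For every choice of its public arguments, Algorithm $\Halve(U,p,\Lambda,c)$ is $O(L^{21}/\Lambda)$-DP and returns $U'\le U$. If the inputs are admissible, then with probability $1-O(Ln^{-5})$,
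\[
U'\ge d\qquad\text{and}\qquad \val_{c'}(U')\ge\val_c(U)-30L\eta\Lambda N.
\]
\end{lem}

The algorithm first selects a set $T$ of hubs and then measures them. Each step is scored by a linear program. Set
\[
\mu=\eta\Lambda c,\qquad \lambda=\eta^2\Lambda c,\qquad\lambda'=\frac{\eta^3\theta\Lambda c}{3J}.
\]

\noindent\textbf{The selection score.} A \emph{route} is either a pair of paths $(P,Q)$ in which $P$ ends where $Q$ starts, or a single path $Q$. In the first case the common vertex is the \emph{hub} and $P$ is the \emph{prefix}. In both cases $Q$ is the \emph{suffix}. The gain of a route from $u$ to $t$ is $p(t)-U(u)$ minus the total weight of its paths. We consider masses $z\ge0$ on routes subject to three kinds of constraints:
\begin{itemize}
\item the routes ending at any vertex have total mass at most $1$;
\item the prefixes containing any edge have total mass at most $c$;
\item the suffixes containing any edge have total mass at most $c'$.
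\end{itemize}
Write these as $Mz\le b$. The matrix $M$ is nonnegative and has at most $3n^2$ rows. Let $z_v$ be the restriction of $z$ to the routes with hub $v$. For $S\subseteq V$ and $x\in[0,2]^S$, let $F_S(x)$ be the maximum of
\[
\gain(z)-\mu\sum_{v\in S}y_v
\]
over all $z\ge0$ that use only hubs in $S$ and all $y\in[0,1]^S$, subject to
\[
Mz\le b,\qquad Mz_v\le y_v\,b\quad\text{and}\quad y_v\le x_v\qquad(v\in S).
\]
Thus $y_v$ is the extent to which hub $v$ is open. Routes without a hub are always allowed. The function $F_S$ is concave and nondecreasing. Let $\opt(S)=F_S(1,\dots,1)$.

\smallskip
\noindent\textbf{The measurement score.} For $T\subseteq V$ and $x\in[0,2]^T$, think of $U(v)-\Lambda x_v$ as a proposed estimate for $v$. Consider the paths that have at least one edge and end in $T$. Give such a $u$-$v$ path $P$ the coefficient
\[
U(v)-\Lambda x_v-U(u)-w(P).
\]
Let $H_T(x)$ be the maximum mass-weighted sum of coefficients, subject only to each edge carrying mass at most $c$. The function $H_T$ is nonnegative, convex and nonincreasing.

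\begin{framed}
\begin{center}\textbf{Algorithm $\Halve(U,p,\Lambda,c)$}\end{center}
\begin{enumerate}
\item Set $S_0=V$ and $T=\emptyset$.
\item For $j=1,\dots,J$:
\begin{enumerate}
\item Draw $x\gets\Sample(F_{S_{j-1}},\lambda,\theta)$.
\item Add to $T$ every $v$ with $x_v>\theta$.
\item Let $S_j$ consist of $T$ and of each vertex of $S_{j-1}\setminus T$ independently with probability $1/2$.
\end{enumerate}
\item Draw $x\gets\Sample(-H_T,\lambda',\eta)$.
\item Return $U'$, where $U'(v)=U(v)-\Lambda(x_v-\eta)_+$ for $v\in T$, and $U'(v)=U(v)$ otherwise.
\end{enumerate}
\end{framed}

We begin the analysis with privacy.

\begin{lem}\label{lem:priv}
$\Halve$ is $O(L^{21}/\Lambda)$-DP.
\end{lem}
\begin{proof}
The feasible regions of both programs are independent of $w$. In the objective, $w_e$ is multiplied by the mass on $e$. This mass is at most $c+c'\le2c$ in the first program and at most $c$ in the second. Hence the sensitivities are $2c$ and $c$. By Lemma~\ref{lem:sample} and composition, the privacy cost is at most
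\[
J\cdot\frac{4\ell c}{\lambda\theta}+\frac{2\ell c}{\lambda'\eta}
=\frac{4J\ell}{\eta^2\theta\Lambda}+\frac{6J\ell}{\eta^4\theta\Lambda}=O(L^{21}/\Lambda).\qedhere
\]
\end{proof}

For the rest of the section the inputs are admissible. A walk $W$ from $u$ to $t$ satisfies $U(u)+w(W)\ge d(t)$. This gives the following.

\begin{obs}\label{obs:gain}
Every path or route has gain at most $\Lambda$, and has positive gain only if it ends in $X$. Optimal solutions for $\val_c$ and $F_S$ may be taken to use only positive gains. They then have total mass at most $N$ and total gain at most $\Lambda N$. In particular, $0\le F_S\le\Lambda N$.
\end{obs}

Next we show that a few hubs suffice to halve the load. The loss is the number of hubs times $\mu$, and the two factors depend on $c$ in opposite ways.

\begin{lem}\label{lem:split}
$\opt(V)\ge\val_c(U)-2\eta\Lambda N$.
\end{lem}
\begin{proof}
The quantity $\val_c(U)$ is the value of a single-commodity flow problem. Flow enters at any $u$ for the price $U(u)$ and crosses edges of capacity $c$ and cost $w_e$. At most one unit leaves at each $t$, earning $p(t)$. The capacities are integers, so some optimal flow is integral. Since $w\ge0$, we may cancel cycles and assume its support is acyclic. Decompose it into paths and discard those of nonpositive gain. At most $N$ paths remain.

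Scan the vertices in reverse topological order of the support. On reaching $v$, if more than $c'$ uncut paths contain $v$, cut all of them at $v$. They become routes with hub $v$. Paths that are never cut become routes without a hub. The total gain is unchanged, and the first two kinds of constraints hold.

Suppose a suffix contains the edge $(u,v)$. Then its path contains $v$ and was still uncut after $v$ was scanned. There are at most $c'$ such paths, so the third kind of constraint holds too.

Each hub takes at least $c'+1>c/2$ paths, so there are at most $2N/c$ hubs. Setting $y_v=1$ on the hubs and $y_v=0$ elsewhere costs at most $2\mu N/c=2\eta\Lambda N$.
\end{proof}

The next lemma shows that Step 2 finds hubs that are almost as good.

\begin{lem}\label{lem:select}
Suppose $c\le2N$. With probability $1-O(Ln^{-5})$, the set $T$ after Step 2 satisfies
\[
\opt(T)\ge\opt(V)-4J\eta\Lambda N\qquad\text{and}\qquad |T|\le\frac{3JN}{\eta^2\theta c}.
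\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:sample}(b) and Observation~\ref{obs:gain}, w.h.p.\ an iteration adds at most $3\Lambda N/(\lambda\theta)=3N/(\eta^2\theta c)$ vertices to $T$. This gives the size bound. A vertex of $S_J\setminus T$ must survive $J$ fair coin tosses, so $S_J=T$ except with probability $n2^{-J}\le n^{-5}$. It remains to prove that in each iteration, w.h.p.,
\begin{equation}\label{eq:step}
\opt(S_j)\ge\opt(S_{j-1})-4\eta\Lambda N.
\end{equation}
Write $S=S_{j-1}$.

\emph{Sampling.} Let $(z^*,y^*)$ attain $\opt(S)$, so that $F_S(y^*)=\opt(S)$. Its objective value is nonnegative, so $\mu\|y^*\|_1\le\Lambda N$, and hence $\lambda\|y^*\|_1\le\eta\Lambda N$. Since $c\le2N$, we also have $\lambda\theta\le\eta\Lambda N$. By Lemma~\ref{lem:sample}(a), w.h.p.
\begin{equation}\label{eq:samp}
F_S(x)\ge\opt(S)-2\eta\Lambda N.
\end{equation}

\emph{Discarding.} Condition on $x$, and let $(z,y)$ attain $F_S(x)$ using only positive gains. The contribution $\nu_v=\gain(z_v)-\mu y_v$ of each hub is nonnegative, since otherwise closing it would improve the objective. Let $R=S\setminus T$, with $T$ taken after Step 2(b). Every $v\in R$ has $y_v\le\theta$. Therefore
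\[
Mz_v\le\theta b\qquad\text{and}\qquad 0\le\nu_v\le\theta\Lambda N\qquad(v\in R).
\]
The second bound holds because $z_v$ sends mass at most $\theta$ to each vertex of $X$. Moreover, $\sum_{v\in R}Mz_v\le b$ and $\sum_{v\in R}\nu_v\le\Lambda N$.

For each $v\in R$, double $(z_v,y_v)$ if $v$ survives Step 2(c), and set it to zero otherwise. Leave the rest of the solution unchanged. Row $i$ of $Mz$ changes by a sum of independent random signs whose squared coefficients sum to at most $\theta b_i^2$. The objective changes by such a sum with squared coefficients summing to at most $\theta(\Lambda N)^2$.

By Hoeffding's inequality, a given row increases by more than $\eta b_i$ with probability at most $e^{-\eta^2/(2\theta)}=n^{-10}$. The objective decreases by more than $\eta\Lambda N$ with at most the same probability. So w.h.p.\ none of these events occurs.

The constraints $Mz_v\le y_vb$ are homogeneous, and $2\theta\le1$. Dividing the modified solution by $1+\eta$ thus gives a feasible solution for $\opt(S_j)$. Since $F_S(x)\le\Lambda N$, its value is at least
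\[
\frac{F_S(x)-\eta\Lambda N}{1+\eta}\ge F_S(x)-2\eta\Lambda N.
\]
Together with \eqref{eq:samp}, this proves \eqref{eq:step}.
\end{proof}

Finally, we replace the prefixes by the published shortcuts.

\begin{lem}\label{lem:measure}
For every $T$, w.h.p.\ Steps 3--4 give $U'\ge d$ and
\[
\val_{c'}(U')\ge\opt(T)-\lambda'(|T|+\eta)-\eta\Lambda N.
\]
\end{lem}
\begin{proof}
Let $r_v=(U(v)-d(v))/\Lambda\in[0,1]$. If $x_v\ge r_v$, every $u$-$v$ path $P$ has coefficient at most $d(v)-U(u)-w(P)\le0$ and can be omitted from the program for $H_T$. Hence $H_T$ does not depend on $x_v$ in that region, and $H_T(r)=0$. By Lemma~\ref{lem:sample}(c) and (a), w.h.p.
\[
x_v\le r_v+\eta\quad(v\in T),\qquad H_T(x)\le\lambda'(|T|+\eta).
\]
The first inequality gives $U'\ge d$.

Let $z$ be optimal for $\opt(T)$, with total mass at most $N$. Its suffixes form a $c'$-missing routing, which we evaluate with the estimates $U'$. A route without a hub loses no gain, because $U'\le U$. A route with a $u$-$v$ prefix $P$ loses
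\[
U'(v)-U(u)-w(P)\le\big(U(v)-\Lambda x_v-U(u)-w(P)\big)_++\eta\Lambda .
\]
The first term on the right is zero if $P$ has no edges. The prefixes put mass at most $c$ on each edge, so the mass-weighted sum of the first terms is at most $H_T(x)$. The second terms sum to at most $\eta\Lambda N$. Since $\gain(z)\ge\opt(T)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Privacy is Lemma~\ref{lem:priv}. The inequality $U'\le U$ holds by construction, and $U'\ge d$ by Lemma~\ref{lem:measure}.

If $N\le c'$, an optimal $c$-missing routing has total mass at most $c'$, so it is also $c'$-missing. Then $\val_{c'}(U')\ge\val_{c'}(U)=\val_c(U)$.

Otherwise $c\le2N$. Lemma~\ref{lem:select} gives $\lambda'|T|\le\eta\Lambda N$, and we also have $\lambda'\eta\le\eta\Lambda N$. By Lemmas~\ref{lem:split}, \ref{lem:select} and \ref{lem:measure}, the total loss is at most $(2+4J+3)\eta\Lambda N\le30L\eta\Lambda N$.
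\end{proof}

\section{New Bounds for Single-Source Distances}

In this section we prove Theorem~\ref{thm:sssp}. It suffices to treat directed graphs. Indeed, replacing each undirected edge by two arcs turns neighbors into vectors at distance at most $2$, which costs a factor of $2$ in $\eps$. We also discard the vertices not reachable from $A$.

Call $U$ \emph{$\Lambda$-accurate} if $d\le U\le d+\Lambda$ and $U=0$ on $A$. For $a\ge0$, let $N_a(U)$ be the number of vertices $t$ with $U(t)-d(t)>a$.

A \emph{pass} with parameters $(\Lambda,a)$ starts from estimates $U_0$ and fixes the prizes $p=U_0-a$. It then applies $\Halve$ with $c=2^L-1,\,2^{L-1}-1,\dots,3,\,1$, feeding each output to the next call.

\begin{lem}\label{lem:pass}
A pass is $O(L^{22}/\Lambda)$-DP. If $U_0$ is $\Lambda$-accurate, then with probability $1-O(L^2n^{-5})$ its output $U_1$ is $\Lambda$-accurate and
\[
N_{a+\Lambda/(2L)}(U_1)\le\tfrac12N_a(U_0).
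\]
\end{lem}
\begin{proof}
Privacy follows by composition. If all $L$ calls succeed, the estimates only decrease and remain at least $d$. So they remain $\Lambda$-accurate, and every call has admissible inputs, with the same $N=N_a(U_0)$.

Since $2^L-1\ge n$, shortest paths from $A$ to the vertices of $X$ form a $(2^L-1)$-missing routing. Its gain is $\sum_t(p(t)-d(t))_+$. A $0$-missing routing uses only single-vertex paths, so $\val_0(U_1)=\sum_t(p(t)-U_1(t))_+$. Summing Lemma~\ref{lem:key} over the levels gives
\[
\sum_t\Big[(p(t)-d(t))_+-(p(t)-U_1(t))_+\Big]\le30L^2\eta\Lambda N=\frac{\Lambda N}{4L}.
\]
Every summand is nonnegative. Suppose $U_1(t)-d(t)>a+\Lambda/(2L)$. Since $U_0\ge U_1$, we have $p(t)-d(t)>\Lambda/(2L)$. The summand for $t$ then equals $\min\{p(t)-d(t),\,U_1(t)-d(t)\}$, which exceeds $\Lambda/(2L)$. There are at most $N/2$ such vertices.
\end{proof}

A \emph{phase} with parameter $\Lambda$ runs $L$ passes, with $a=i\Lambda/(2L)$ for $i=0,\dots,L-1$. Since $n/2^L<1$, we obtain:

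\begin{cor}\label{cor:phase}
A phase is $O(L^{23}/\Lambda)$-DP. With probability $1-O(L^3n^{-5})$, it turns $\Lambda$-accurate estimates into $(\Lambda/2)$-accurate estimates.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:sssp}]
Publish $\hat w$ from Lemma~\ref{lem:edges} and let $\hat d=\dist_{\hat w}(A,\cdot)$. W.h.p., $\hat d$ is $\Lambda_0$-accurate for $\Lambda_0=2\tau n$.

Next replace each $w_e$ by the nearest point of the interval $[(\hat w_e-2\tau)_+,\hat w_e]$. For fixed $\hat w$ this maps neighbors to neighbors, and w.h.p.\ it changes nothing. It is needed only for the running time.

Starting from $U=\hat d$, run phases with $\Lambda=\Lambda_0,\Lambda_0/2,\Lambda_0/4,\dots$ as long as $\Lambda\ge\Lambda^*=CL^{23}/\eps$. Here $C$ is a large constant. The privacy costs of the phases form a geometric series, whose sum is at most $\eps/6$. There are $O(L)$ phases. By Corollary~\ref{cor:phase}, the final estimates are $\Lambda^*$-accurate except with probability $O(L^4n^{-5})\le n^{-4}$.

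\smallskip
\emph{Running time.} Both scores can be evaluated by linear programs of polynomial size. For $F_S$, use one arc flow for the routes without a hub. For each hub, use one arc flow for its prefixes and one, of the same value, for its suffixes. Flow decomposition recovers the routes, and dropping cycles does no harm because $w\ge0$. The score $H_T$ is a single flow problem.

To apply Fact~\ref{fact:lc}, we bound the Lipschitz constants in every execution, including unsuccessful ones. There are $O(L^3)$ calls to $\Halve$, and each lowers an estimate by at most $2\Lambda_0$. So at all times
\[
\hat d-O(L^3\Lambda_0)\le U\le\hat d\qquad\text{and}\qquad p\le\hat d.
\]
Since $w\ge\hat w-2\tau$, every route has gain at most $\Gamma=O(L^3\Lambda_0)$.

The routes with hub $v$ have total mass at most $ny_v$. Scaling them down shows that decreasing $x_v$ by $\xi$ decreases $F_S$ by at most $\xi n\Gamma$. The function $H_T$ is $\Lambda cn^2$-Lipschitz in each coordinate. In all calls $\beta=L^{O(1)}/(\Lambda c)$, and $\Lambda_0/\Lambda\le n$. Hence the logarithm of each density is concave and $\mathrm{poly}(n)$-Lipschitz.

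Implement each call to $\Sample$ by Fact~\ref{fact:lc}, with $\kappa$ equal to the privacy cost of that call. Note that $1/\Lambda_0\le\kappa\le1/6$. This at most triples the privacy cost of the call and at most doubles its failure probabilities. The total privacy cost is at most $\eps/2+3\cdot\eps/6=\eps$.
\end{proof}

\section{New Bounds for All-Pairs Distances}

All three applications run Theorem~\ref{thm:sssp} on several source sets. Fact~\ref{fact:comp} and a union bound give the following.

\begin{cor}\label{cor:many}
Consider $m\le n^2$ public instances, each a source set in a subgraph of $G$ or of its reverse. With probability $1-n^{-2}$, all their distances can be overestimated by at most $\alpha_m$, and never underestimated, where
\[
\alpha_m=\tO(m/\eps)\ \text{ under $\eps$-DP},\qquad\alpha_m=\tO\big(\sqrt{m\log(1/\delta)}/\eps\big)\ \text{ under $(\eps,\delta)$-DP}.
\]
\end{cor}

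\noindent\textbf{General Graphs.}
\begin{proof}[Proof of Theorem~\ref{thm:apsp}]
Let $h\le n$ be a positive integer. Sample $q=\lceil4(n/h)\ln n\rceil$ vertices uniformly and independently. Use half of the privacy budget to publish $\hat w$ from Lemma~\ref{lem:edges}. Use the other half, through Corollary~\ref{cor:many}, to publish for each sampled $z$ estimates $U_z^{\rm in}(u)$ of $\dist_w(u,z)$ and $U_z^{\rm out}(v)$ of $\dist_w(z,v)$. Output
\[
D(u,v)=\min\Big\{\dist_{\hat w}(u,v),\ \min_z\big(U^{\rm in}_z(u)+U_z^{\rm out}(v)\big)\Big\}.
\]
When these subroutines succeed, every candidate is at least $\dist_w(u,v)$.

Fix one shortest path for each pair. With probability at least $1-n^{-2}$, each of these paths that has at least $h$ vertices contains a sampled vertex. Such a pair has error at most $2\alpha_{2q}$. Every other pair has error at most $2\tau h$, by the first candidate.

Under $\eps$-DP the error is $\tO((h+n/h)/\eps)$, and we take $h=\lceil\sqrt n\rceil$. Under $(\eps,\delta)$-DP it is $\tO((h+\sqrt{(n/h)\log(1/\delta)})/\eps)$, and we take $h=\lceil(n\ln(1/\delta))^{1/3}\rceil$. If this value exceeds $n$, then $\hat w$ alone gives the bound.
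\end{proof}

\noindent\textbf{Separable Graphs.}
\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Decompose $G$ recursively. The only piece at level $0$ is $G$. The children of a piece are the components left after removing its separator. There are $O(\log n)$ levels, and the decomposition is public.

Let $G_i$ be the disjoint union of the pieces at level $i$. For $j\le s$, let $A_{i,j}$ contain the $j$th separator vertex of each piece at level $i$ that has one. Apply Corollary~\ref{cor:many} to every $A_{i,j}$, in $G_i$ and in its reverse. This uses $m=O(s\log n)$ instances. It estimates the distances, within each piece, to and from each of its separator vertices.

For a pair $u,v$, output the smallest estimated length of a $u$-$z$-$v$ walk, over all pieces containing $u$ and $v$ and all their separator vertices $z$. This is never an underestimate. A shortest $u$-$v$ path meets the separator of the deepest piece that contains the whole path. So the error is at most $2\alpha_m$.
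\end{proof}

\noindent\textbf{Distances with Stretch.} We use the random sets from Matou\v sek's embedding into $\ell_\infty$. Their distribution does not depend on the metric, so drawing them costs no privacy.

\begin{fact}[\cite{Mat96}; see also {\cite[Section 15.7]{Mat02}}]\label{fact:mat}
For $2\le k\le\log_2n$, one can efficiently sample $m=O(kn^{1/k}\log n)$ nonempty subsets of $V$, from a distribution depending only on $V$ and $k$, with the following property. For every pseudometric $\rho$ on $V$, with probability $1-O(1/n)$, every pair $u,v$ has a sampled set $A$ with $|\rho(A,u)-\rho(A,v)|\ge\rho(u,v)/(2k-1)$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
We may assume $G$ is connected. To see this, join its components into a tree by edges of public weight zero. These edges are bridges, so they change no distance within a component.

Apply Corollary~\ref{cor:many} to the sets of Fact~\ref{fact:mat}, obtaining estimates $U_A$. Let $\Delta(u,v)=\max_A|U_A(u)-U_A(v)|$. By Fact~\ref{fact:mat} and the triangle inequality,
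\[
\frac{\dist_w(u,v)}{2k-1}-\alpha_m\le\Delta(u,v)\le\dist_w(u,v)+\alpha_m .
\]
Output $D(u,v)=(2k-1)(\Delta(u,v)+\alpha_m)$. This satisfies the theorem with $\alpha=2(2k-1)\alpha_m$.
\end{proof}

\end{document}
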